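\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\King}{\overline{\nabla}}
\newcommand{\one}{\mathbf 1}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\e}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
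\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Dynamics of Poisson-Dirichlet condensates]{Dynamics of Poisson-Dirichlet condensates\\ in zero-range processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Zero-range process, condensation, Poisson-Dirichlet distribution, Dirichlet form, scaling limit, coarsening}

\begin{abstract}
Zero-range processes on $L$ sites with stationary weights decaying like $\theta/(nL)$ condense into macroscopic clusters with Poisson-Dirichlet sizes. We determine how these clusters evolve. On the complete graph and on tori of dimension $d\geq2$, including driven systems in $d\geq 3$, the ranked cluster sizes converge in the thermodynamic limit to one and the same diffusion on partitions, for initial laws with uniformly integrable densities. The limit is not the Ethier-Kurtz diffusion. It is associated with the Euclidean Dirichlet form of the Poisson-Dirichlet distribution, and the sum of its squared parts is not a semimartingale. We identify it by showing that polynomials are dense in the weak Sobolev space of this form. On the complete graph we also prove that the relative entropy becomes bounded in arbitrarily short macroscopic time from every initial configuration, so that all limit points follow this diffusion at positive times.
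\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and results}

\subsection{Mathematical setting and motivation}

Let $\Lambda=\{1,\dots,L\}$ and let $\Omega_{L,N}$ be the set of configurations $\eta\in\N_0^\Lambda$ with $N$ particles. Given positive weights $(w_L(n))_{n\geq0}$, put $u_L(0)=0$ and $u_L(n)=w_L(n-1)/w_L(n)$. Let $r=r_L$ be an irreducible transition kernel on $\Lambda$ which is invariant under a transitive group of permutations. The \emph{zero-range process} $(\eta(t))_{t\geq0}$ has generator
\begin{equation}\label{eq:gen}
\cL f(\eta)=\sum_{x,y\in\Lambda}r(x,y)\,u_L(\eta_x)\big[f(\eta-e_x+e_y)-f(\eta)\big]\,,
\end{equation}
where $e_x$ is the indicator of the site $x$. Its stationary distribution is
\[
\pi_{L,N}[\eta]=\frac1{Z_{L,N}}\prod_{x\in\Lambda}w_L(\eta_x)\,,\qquad\eta\in\Omega_{L,N}\,.
\]
Limits are taken as $L,N\to\infty$ with $N/L\to\rho>0$, and $\nu(f)$ stands for the integral of $f$ against a measure $\nu$. Sites that hold a positive fraction of the particles are recorded by the map $T$, which lists the numbers $\eta_x/N$ in decreasing order. It takes values in the Kingman simplex
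\[
\King=\Big\{p=(p_i)_{i\geq1}:\ p_1\geq p_2\geq\dots\geq0,\ \sum_ip_i\leq1\Big\}\,,
\]
which is compact in the product topology.

Chleboun, Gabriel and Grosskinsky \cite{CGG22}, extending \cite{JCG20}, found general conditions under which the law of $T\eta$ under $\pi_{L,N}$ converges to $\PD_{[0,\alpha]}(\theta)$, the Poisson-Dirichlet distribution with parameter $\theta$ and total mass $\alpha$. The essential one is that $w_L(n)\simeq\theta/(nL)$ for $n$ of order $N$. Their leading example is the zero-range process with
\begin{equation}\label{eq:example}
u_L(n)=\begin{cases}1&\text{if }1\leq n\leq A\,,\\ L/\theta&\text{if }n=A+1\,,\\ n/(n-1)&\text{if }n>A+1\,,\end{cases}
\end{equation}
for which $\alpha=1-A/(2\rho)$ at densities $\rho>A/2$. The split-merge dynamics in their proof is only a device. In their last section they ask for the true dynamics of the condensate, including its formation from homogeneous initial conditions, and they point to the diffusion of Ethier and Kurtz \cite{EK81} as a possible scaling limit.

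This question has since been answered for inclusion processes on the complete graph. The limit there is the Ethier-Kurtz diffusion \cite{CGG24}, or a modulated version of it when there is a bulk \cite{Ga25}. Both proofs use that the rates of large clusters are linear in the occupation numbers, which allows the generators to be compared on polynomials. For zero-range processes, scaling limits for several competing clusters are known on a fixed finite lattice \cite{BJL17,ABCJ23,BCL26}. In the thermodynamic limit there are results on the motion of a single condensate \cite{AGL17}, and further static results for size-dependent weights \cite{BCGJ26}. We know of no earlier scaling limit for the cluster dynamics of \eqref{eq:example}, on any graph.

The obstacle is that in a zero-range process all clusters exchange particles at essentially the same rate, whatever their size, while their number diverges with $L$. The drift of a macroscopic cluster is then dominated by the smallest clusters and by the bulk. One cannot expect the generator applied to a smooth function of the large parts to converge, and we will see that this difficulty leaves a trace in the limit process.

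\subsection{Main results}

We begin with the limit. Fix $\theta>0$ and $\alpha\in(0,1]$, and write $\mu=\PD_{[0,\alpha]}(\theta)$. The support of $\mu$ is $\King_\alpha=\{p\in\King:\sum_ip_i\leq\alpha\}$. Let $\cP$ be the algebra generated by $1$ and the power sums $\varphi_k(p)=\sum_ip_i^k$, $k\geq2$, and define
\begin{equation}\label{eq:form}
\cE(F,F')=\mu\Big(\sum_{i\geq1}\partial_iF\,\partial_iF'\Big)\,,\qquad F,F'\in\cP\,.
\end{equation}
The \emph{weak Sobolev space} $W$ consists of all $v\in L^2(\mu)$ that have a square integrable gradient in the sense of distributions, where only transfers of mass between two parts are tested. The precise formulation is Definition \ref{def:W}.

\begin{theorem}\label{thm:diffusion}
Let $\theta>0$ and $\alpha\in(0,1]$.
\begin{enumerate}[label=(\alph*)]
\item The form \eqref{eq:form} is closable in $L^2(\mu)$, and the domain of its closure is all of $W$. The closure is a regular, strongly local Dirichlet form, and so defines a conservative $\mu$-reversible diffusion $X$ on $\King_\alpha$.
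\item The generator $\cG$ of $X$ has spectral gap at least $2(1+\theta)/\alpha^2$. The polynomial $V=\varphi_3-\frac3{4\alpha}\varphi_2^2$ lies in its domain, and $\cG V=3\alpha-3(1+\theta)\varphi_2/\alpha$.
\item For the stationary process, $(\varphi_2(X_t))_{t\geq0}$ is not a semimartingale.
\end{enumerate}
\end{theorem}

\begin{remark}
Informally, the parts of $X$ are Bessel processes of dimension zero, subject to a common shift that preserves their sum. We do not use this picture. Part (c) indicates that the shift has infinite variation. It also separates $X$ from the Ethier-Kurtz diffusion, for which all polynomials are semimartingales. Other dynamics with Poisson-Dirichlet equilibria are discussed in \cite{FS26}.
\end{remark}

The geometry enters through the Green function of a single random walk. Put $Q=r-\mathrm{Id}$ and
\[
G(x,y)=\int_0^\infty\Big(e^{tQ}(x,y)-\frac1L\Big)dt\,,\qquad G_L=G(x,x)\,.
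\]
Define $G^s$ and $G^s_L$ in the same way from the symmetric part of $Q$. The rescaled partition process is
\[
X^L_t=T\eta(tN^2G_L)\,,\qquad t\geq0\,.
\]
We make two static assumptions and one on the geometry.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} For every $\e>0$ we have $\sup_{\e N\leq n\leq N}|nLw_L(n)-\theta|\to0$.
\item\label{A2} The laws of $T\eta$ under $\pi_{L,N}$ and under $\pi_{L,N-1}$ converge weakly to $\mu$.
\item\label{A3} $G_L^s=O(G_L)$ and $\frac1L\sum_{y}|G(y,x)|^3=o(G_L)$.
\end{enumerate}

\begin{theorem}\label{thm:main}
Assume \ref{A1}--\ref{A3}. Suppose that the densities of the laws of $\eta(0)$ with respect to $\pi_{L,N}$ are uniformly integrable, and that the law of $X_0^L$ converges weakly to $\nu$. Then $\nu\ll\mu$, and $X^L$ converges in law in $D([0,\infty),\King)$ to the diffusion $X$ started from $\nu$.
\end{theorem}

\begin{remark}
(a) Assumptions \ref{A1} and \ref{A2} are the main hypothesis and the conclusion of the theorems of \cite{CGG22}. So Theorem \ref{thm:main} applies to all positive weights for which that paper finds a non-trivial Poisson-Dirichlet limit. We need no expansion of the rates, and no further condition on the bulk or on intermediate scales.

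(b) Assumption \ref{A3} holds on the complete graph and on transitive expanders. It also holds on the discrete torus for every finite-range walk in $d\geq3$, with or without drift, and for every centred finite-range walk in $d=2$. The time scale is of order $N^2\log L$ in the last case and $N^2$ in the others, see Section \ref{sec:app}.

(c) Bounded relative entropy implies uniform integrability. One may for instance condition $\pi_{L,N}$ on $T\eta$ lying in any open set that meets $\King_\alpha$.
\end{remark}

Homogeneous configurations are too far from equilibrium for Theorem \ref{thm:main}. To treat them we need to control the weights on all scales.
\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} There is $A\in\N_0$ such that $w_L(n)\to w(n)>0$ for $0\leq n\leq A$, where $\sum_{n\leq A}w(n)=1$ and $\rho>\rho_c:=\sum_{n\leq A}nw(n)$.
\item\label{B2} There is $C$ such that $C^{-1}\leq nLw_L(n)\leq C$ for $A<n\leq N$.
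\end{enumerate}
The process \eqref{eq:example} satisfies \ref{A1}, \ref{B1} and \ref{B2} for every $\theta>0$ and $\rho>A/2$. We write $H$ for relative entropy.

\begin{theorem}\label{thm:any}
Assume \ref{A1}, \ref{B1} and \ref{B2}. Then \ref{A2} holds with $\alpha=1-\rho_c/\rho$.

Suppose in addition that $r\equiv1/L$, and let the initial laws be arbitrary. Then every subsequence has a further subsequence along which, for every $s>0$, the process $(X^L_{s+t})_{t\geq0}$ converges in law to $X$ started from some $\nu_s\ll\mu$. For all $t>0$,
\[
H(\nu_t\,|\,\mu)\leq C(1+t^{-2})\,,\qquad\|\nu_t-\mu\|_{TV}\leq\frac Ct\,,\qquad\nu_t(\varphi_3)\geq3\alpha t-Ct^{3/2}\,,
\]
where $C$ does not depend on the initial laws.
\end{theorem}

\begin{remark}\label{rem:open}
The last inequality says that clusters of size at least of order $N\sqrt t$ are present at a small time $t$, in the mean square sense. For the rates $u_L(n)=n/(n-1+\theta/L)$ and homogeneous initial conditions, Proposition \ref{prop:coarse} gives an upper bound of the same order. We do \emph{not} prove that the entrance law $(\nu_s)_{s>0}$ is determined by the limit of $X_0^L$. This is the only reason for the subsequences in Theorem \ref{thm:any}.
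\end{remark}

\subsection{Key steps of the proofs}

We work with bilinear forms and never with the limiting generator. The form of \eqref{eq:gen} is an average of forms of a single random walk, obtained by adding one particle to a frozen configuration. From this we deduce that functions of bounded energy have limit points in $W$. We also deduce that smooth functions of the partition can be corrected by the Green function so that the microscopic form reproduces \eqref{eq:form}. The correction is in the spirit of the oscillating test functions of \cite{CM97}. We then pass to the limit through resolvents, as is done in other settings in \cite{KS03,LMS25}.

These two facts identify a limit only if smooth functions are dense in $W$. Density statements of this type are a known obstacle in infinite dimensions, and one had to be assumed in the particle approximation of the Wasserstein diffusion in \cite{AvR10}. We approximate $v\in W$ by Bernstein polynomials built from Ewens samples. An exact identity expresses their gradients through the gradient of $v$. The resulting energy bound is too weak for a single degree, but it telescopes under logarithmic averaging over the degree.

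For Theorem \ref{thm:any} we prove logarithmic Sobolev inequalities with a defect that is bounded in $L$. Removing a size-biased cluster turns $\pi_{L,N}$ into a product measure restricted to a half-space, an idea related to \cite{ABT99,AL09}. We then thin the sites at random in such a way that the retained ones carry exactly the equilibrium of a Moran model, for which the inequality is explicit.

Section \ref{sec:back} collects facts on partitions. Theorems \ref{thm:diffusion}, \ref{thm:main} and \ref{thm:any} are proved in Sections \ref{sec:diffusion}, \ref{sec:main} and \ref{sec:any}. Section \ref{sec:app} treats examples, and Appendix \ref{app:moran} contains the estimate for the Moran model. Constants $c,C>0$ may change from line to line and never depend on $L$.

\section{Background on partitions}\label{sec:back}

The map $p\mapsto\alpha p$ sends $\PD(\theta)=\PD_{[0,1]}(\theta)$ to $\PD_{[0,\alpha]}(\theta)$ and changes \eqref{eq:form} by the factor $\alpha^{-2}$. In this section and the next we therefore take $\alpha=1$. The definitions in Section \ref{sec:W} apply verbatim to every $\alpha$.

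\subsection{The Poisson-Dirichlet distribution and sampling}

The following facts can be found in \cite{Pi96,Pi06}. Write $p^i$ and $p^{ij}$ for $p$ with the indicated parts deleted. A size-biased part has law $\mathrm{Beta}(1,\theta)$, and the normalised remainder is an independent copy of $p$. Thus, for $\Phi\geq0$,
\begin{align}
\mu\Big(\sum_i\Phi(p_i,p^i)\Big)&=\theta\int_0^1\frac{(1-x)^{\theta-1}}{x}\int\Phi\big(x,(1-x)q\big)\,\mu[dq]\,dx\,,\label{eq:mecke1}\\
\mu\Big(\sum_{i\neq j}\Phi(p_i,p_j,p^{ij})\Big)&=\theta^2\iint_{\substack{x,y>0\\x+y<1}}\frac{(1-x-y)^{\theta-1}}{xy}\nonumber\\
&\qquad\qquad\times\int\Phi\big(x,y,(1-x-y)q\big)\,\mu[dq]\,dx\,dy\,.\label{eq:mecke2}
\end{align}

Given $p\sim\mu$, let $I_1,I_2,\dots$ be independent with $\PP[I_k=i\,|\,p]=p_i$. Let $\Pi_n$ be the partition of $\{1,\dots,n\}$ according to the values of $I_1,\dots,I_n$. Then $p$ is almost surely a function of $(\Pi_n)_{n\geq1}$. Given $\Pi_n$, with block sizes $(n_b)_b$, the following holds.
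\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} The point $n+1$ joins the block $b$ with probability $n_b/(n+\theta)$, and forms a new block with probability $\theta/(n+\theta)$.
\item\label{S2} The parts of $p$ belonging to the blocks, together with the total mass of the other parts, form a Dirichlet vector with parameters $((n_b)_b,\theta)$. The other parts, once normalised, form an independent $\PD(\theta)$ partition.
\end{enumerate}

\subsection{Weak derivatives}\label{sec:W}

Let $\cC$ be the algebra of functions
\begin{equation}\label{eq:cyl}
F(p)=\Phi\Big(\sum_i\phi_1(p_i),\dots,\sum_i\phi_m(p_i)\Big)
\end{equation}
with $\Phi\in C^\infty(\R^m)$, $\phi_k\in C^\infty(\R)$ and $\phi_k(0)=\phi_k'(0)=0$. Let $\cC_0$ be the subalgebra in which the $\phi_k$ vanish on $(-\infty,\e]$ for some $\e>0$. Both $\cP$ and $\cC_0$ are contained in $\cC$ and are dense in $C(\King)$. We write $\partial F=(\partial_iF)_i$, and $|\cdot|$ for the norm of $\ell^2$.

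\begin{definition}\label{def:W}
A function $v\in L^2(\mu)$ belongs to $W$, with gradient $g=(g_i)_{i\geq1}$, if $\mu(|g|^2)<\infty$ and
\begin{equation}\label{eq:ibp}
\mu\Big(\sum_{i\neq j}p_ip_j\Big[(g_i-g_j)\,\psi(p_i,p_j)+v\,(\partial_1\psi-\partial_2\psi)(p_i,p_j)\Big]f(p^{ij})\Big)=0
\end{equation}
for all $\psi\in C_c^\infty((0,\infty)^2)$ and $f\in C(\King)$. We put $\|v\|_W^2=\mu(v^2)+\mu(|g|^2)$.
\end{definition}

\begin{lemma}\label{lem:W}
\begin{enumerate}[label=(\alph*)]
\item Condition \eqref{eq:ibp} holds if and only if, for $ds\otimes\mu$-almost every $(s,q)$, the value of $v$ at the partition with parts $x$, $s-x$ and $(1-s)q$ is weakly differentiable in $x\in(0,s)$, with derivative $g_i-g_j$. Here $i$ and $j$ are the ranks of $x$ and $s-x$.
\item The gradient is unique and $W$ is a Hilbert space. The chain rule and the rule for products with elements of $\cC$ hold in $W$, and $g=0$ almost everywhere on each level set of $v$.
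\item Every $F\in\cC$ belongs to $W$ with gradient $\partial F$, and lies in the closure of $\cC_0$ in $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{eq:mecke2}, the factor $p_ip_j$ turns \eqref{eq:ibp} into an integral against $(1-s)^{\theta-1}dx\,ds\,\mu[dq]$, where $s=x+y$. One direction is now integration by parts in $x$. For the other, take $\psi(x,y)=a(x/s)b(s)$ with $a,b\in C_c^\infty(0,1)$, let $b$ and $f$ vary, and let $a$ run through a countable dense set.

(b) By (a) the differences $g_i-g_j$ are determined by $v$. They determine $g$ because $g_j\to0$. Completeness holds because \eqref{eq:ibp} is preserved under $L^2$ limits. The other statements follow from (a) and their one-dimensional versions.

(c) The first claim follows from (a). For the second, multiply each $\phi_k$ by $\chi(\cdot/\e)$, where $\chi$ is smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. This changes $\phi_k(s)$ by $O(s^2)$ and $\phi_k'(s)$ by $O(s)$, and only for $s\leq2\e$. It remains to note that $\sum_ip_i^2\one\{p_i\leq2\e\}\leq2\e$.
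\end{proof}

We extend $\cE$ to $W$ by means of the weak gradient, and write $\cE(v)=\cE(v,v)$.

\section{Proof of Theorem \ref{thm:diffusion}}\label{sec:diffusion}

\subsection{Density of polynomials}

The theorem rests on the following result.

\begin{proposition}\label{prop:dense}
For every $\theta>0$, the algebra $\cP$ is dense in $W$.
\end{proposition}

For bounded $v$ define
\[
v_n(\lambda)=\E[v(p)\,|\,\Pi_n=\lambda]\qquad\text{and}\qquad B_nv(p)=\E[v_n(\Pi_n)\,|\,p]\,.
\]
By inclusion-exclusion, $\PP[\Pi_n=\lambda\,|\,p]$ is a polynomial in $\sum_ip_i=1,\varphi_2,\dots,\varphi_n$, so $B_nv\in\cP$. The operators $B_n$ are contractions in $L^2(\mu)$, and $B_nv\to v$ in $L^2(\mu)$ by martingale convergence.

Let $\lambda$ be a partition of $\{1,\dots,n-1\}$ and $b$ one of its blocks. We form $\lambda^b$ by adding the point $n$ to $b$, and $\lambda^*$ by adding it as a singleton. We form $\lambda^{b*}$ by adding $n+1$ to $\lambda^b$ as a singleton. The proof of the next lemma is given after that of the proposition.

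\begin{lemma}\label{lem:identity}
If $v\in W$ is bounded and has gradient $g$, then
\[
v_n(\lambda^b)-v_n(\lambda^*)=\frac1{n+\theta}\,\E\big[g_{I_n}-g_{I_{n+1}}\,\big|\,\Pi_{n+1}=\lambda^{b*}\big]\,.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:dense}]
By the chain rule it suffices to approximate a bounded $v\in W$.

\emph{Step 1: the energy of $B_nv$.} Let $\xi_i=\#\{k\leq n-1:I_k=i\}$. Since $v_n$ depends only on block sizes, we may evaluate it at occupation vectors. Differentiating the multinomial sum gives
\[
(\partial_i-\partial_j)B_nv=n\,\E\big[v_n(\xi+e_i)-v_n(\xi+e_j)\,\big|\,p\big]\,.
\]
As $j\to\infty$ we have $\partial_jB_nv\to0$ and $\PP[\xi_j=0\,|\,p]\to1$. Hence
\[
\partial_iB_nv=n\,\E\big[v_n(\xi+e_i)-v_n(\Pi_{n-1}^*)\,\big|\,p\big]\,.
\]
The integrand vanishes if $\xi_i=0$. By Jensen's inequality,
\[
\cE(B_nv)\leq n^2\sum_\lambda\PP[\Pi_{n-1}=\lambda]\sum_{b\in\lambda}\big(v_n(\lambda^b)-v_n(\lambda^*)\big)^2\,.
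\]
By \ref{S1}, $\PP[\Pi_{n+1}=\lambda^{b*}]\geq\PP[\Pi_{n-1}=\lambda]\,\theta n_b/(n+\theta)^2$. Lemma \ref{lem:identity} and Jensen's inequality therefore yield
\begin{equation}\label{eq:Bn}
\cE(B_nv)\leq\frac{n^2}\theta\,\E\sum_{i\neq j}p_ip_j(g_i-g_j)^2\,\frac{\one\{\xi_i\geq1,\ \xi_j=0\}}{\xi_i}\,.
\end{equation}
Let $\xi'$ be the occupation vector of the first $n$ points, and put $k_n(s)=1-(1-s)^n$. Using $1/\xi_i\leq2/(\xi_i+1)$ and the form of the multinomial weights,
\begin{align*}
np_i\,\E\Big[\frac{\one\{\xi_i\geq1,\ \xi_j=0\}}{\xi_i}\,\Big|\,p\Big]&\leq2\,\PP[\xi_i'\geq1,\ \xi_j'=0\,|\,p]\\
&\leq2(1-p_j)^{n-1}\min(1,np_i)\leq4(1-p_j)^{n-1}k_n(p_i)\,.
\end{align*}

\emph{Step 2: averaging over $n$.} For $n\leq M$ we have $k_n\leq k_M$, and moreover $\sum_{n\leq M}s(1-s)^{n-1}=k_M(s)$. With $K_M(p)=\sum_ik_M(p_i)$ we obtain from \eqref{eq:Bn}
\[
\sum_{n\leq M}\frac{\cE(B_nv)}n\leq\frac4\theta\,\mu\Big(\sum_{i,j}k_M(p_i)k_M(p_j)(g_i-g_j)^2\Big)\leq\frac8\theta\,\mu\big(K_M|g|^2\big)\,.
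\]
Put $h_M=\sum_{n\leq M}1/n$ and $\bar B_M=h_M^{-1}\sum_{n\leq M}B_n/n$. By convexity,
\begin{equation}\label{eq:average}
\cE(\bar B_Mv)\leq\frac8{\theta}\,\mu\Big(\frac{K_M}{h_M}\,|g|^2\Big)\,.
\end{equation}

\emph{Step 3: removing the weight.} The variable $K_M$ is the conditional mean, given $p$, of the number of blocks of $\Pi_M$. By Jensen's inequality and \ref{S1},
\[
\mu(e^{K_M})\leq\prod_{k=0}^{M-1}\Big(1+\frac{2\theta}{\theta+k}\Big)\leq3e^{2\theta h_M}\,.
\]
With $R=2\theta+3$ it follows that $\mu[K_M\geq Rh_M]\leq3M^{-3}$. Almost surely $K_M=M+\sum_i(k_M(p_i)-Mp_i)$, which belongs to $\cP$. This gives $|\partial_iK_M|\leq Mk_M(p_i)$, and so $|\partial K_M|^2\leq M^2K_M$.

Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\chi_M=\chi(K_M/(Rh_M))$. Then $\chi_M\to1$ in probability and $\cE(\chi_M)\leq CM^2M^{-3}$. Hence $v\chi_M\to v$ in $W$. The gradient of $v\chi_M$ vanishes where $K_M>2Rh_M$, so \eqref{eq:average} shows that
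\[
\cE\big(\bar B_M(v\chi_M)\big)\leq\frac{16R}\theta\,\cE(v\chi_M)\,.
\]
The polynomials $\bar B_M(v\chi_M)$ are thus bounded in $W$, and they converge to $v$ in $L^2(\mu)$. They therefore converge weakly in $W$, and $v$ lies in the closure of the subspace $\cP$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:identity}]
Condition on $\Pi_n=\lambda^*$. Write the parts belonging to $b$ and to the singleton $\{n\}$ as $s(1-y)$ and $sy$, and let $q$ collect all other parts. By \ref{S2}, $y$ has law $\mathrm{Beta}(1,n_b)$ and is independent of $(s,q)$. Furthermore $(s,q)$ is distributed as the part belonging to $b$ and the other parts, given $\Pi_n=\lambda^b$.

Let $f(y)$ be the value of $v$ at the partition with parts $s(1-y)$, $sy$ and $q$. By Lemma \ref{lem:W}(a) we may take $f$ locally absolutely continuous, with $f'(y)=s(g_*-g_b)$ in the obvious notation. Since $|f'|\leq2|g|$, the derivative is almost surely integrable near $0$. Let $\E'$ denote the average over $(s,q)$. Integration by parts gives
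\[
v_n(\lambda^*)-\E'f(0+)=\E'\int_0^1s\,(g_*-g_b)\,(1-y)^{n_b}\,dy\,.
\]
Given $\Pi_{n+1}=\lambda^{b*}$, the corresponding variable $y$ has density $(n_b+1)(1-y)^{n_b}$, and the law of $(s,q)$ is reweighted by $s(n+\theta)/(n_b+1)$, again by \ref{S2}. The right-hand side above therefore equals $(n+\theta)^{-1}\E[g_{I_{n+1}}-g_{I_n}\,|\,\Pi_{n+1}=\lambda^{b*}]$.

It remains to show that $\E'f(0+)=v_n(\lambda^b)$. Let $m_\e$ be the law of the above partition when $y$ is instead uniform on $[\e,2\e]$, with $\e\leq1/4$. Then $m_\e(v)\to\E'f(0+)$ as $\e\to0$, while $m_\e$ converges weakly to the law of $p$ given $\Pi_n=\lambda^b$. As $C(\King)$ is dense in $L^2(\mu)$, it is enough to show that the densities $dm_\e/d\mu$ are bounded in $L^2(\mu)$. Let $N_i$ count the $j\neq i$ with $\e p_i\leq p_j\leq4\e p_i$. With constants depending on $\lambda$,
\[
\frac{dm_\e}{d\mu}\leq\frac C\e\sum_{i\neq j}p_ip_j\one\{\e p_i\leq p_j\leq4\e p_i\}\leq4C\sum_ip_iN_i\,.
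\]
The second moment of the number of parts in $[a,4a]$ is bounded uniformly in $a>0$. This is trivial for $a\geq1/16$, and follows from \eqref{eq:mecke1} and \eqref{eq:mecke2} otherwise. By Jensen's inequality and \eqref{eq:mecke1}, $\mu((\sum_ip_iN_i)^2)\leq\mu(\sum_ip_iN_i^2)\leq C$.
\end{proof}

\subsection{The diffusion and its properties}

\begin{proof}[Proof of Theorem \ref{thm:diffusion}]
(a) By Lemma \ref{lem:W}, $(\cE,W)$ is a closed, Markovian and strongly local extension of $(\cE,\cP)$. By Proposition \ref{prop:dense} it is the closure, and it is regular. Since $\cE(1)=0$, it defines a conservative reversible diffusion \cite[Theorems 7.2.1 and 7.2.2]{FOT11}.

(b) The Ethier-Kurtz operator $\mathcal A=\sum_{i,j}p_i(\delta_{ij}-p_j)\partial_i\partial_j-\theta\sum_ip_i\partial_i$ satisfies $-\mu(F\mathcal AF')=\mu(\mathrm{Cov}_p(\partial F,\partial F'))$ on $\cP$, where $\mathrm{Cov}_p$ is the covariance under the probability vector $p$. Its spectral gap is $2(1+\theta)$, see \cite{EK81,Et92}. The bound on the gap of $\cG$ follows from $\mathrm{Cov}_p(\partial F,\partial F)\leq|\partial F|^2$. Next, $\partial_iV=3p_i(p_i-\varphi_2)$, so that $\partial V\cdot\partial F=\frac32\mathrm{Cov}_p(\partial\varphi_2,\partial F)$. Hence
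\[
\cE(V,F)=-\tfrac32\mu(F\mathcal A\varphi_2)=-\mu\big(F\,[3-3(1+\theta)\varphi_2]\big)
\]
for $F\in\cP$, and by density for $F\in W$.

(c) Suppose that $\varphi_2(X)$ is a semimartingale. Then the forward Riemann sums
\[
\sum_{k<n}F(X_{k/n})\big[\varphi_2(X_{(k+1)/n})-\varphi_2(X_{k/n})\big]
\]
are bounded in probability, uniformly over $n$ and over $F\in\cC$ with $|F|\leq2$. By reversibility so are the sums with $F(X_{(k+1)/n})$ in place of $F(X_{k/n})$. By Fukushima's decomposition into a martingale and a process of zero energy \cite[Section 5.2]{FOT11}, the difference of the two sums converges in probability to
\[
J(F)=2\int_0^1(\partial F\cdot\partial\varphi_2)(X_t)\,dt\,.
\]
So the family $\{J(F):|F|\leq2\}$ is bounded in probability.

Take $\chi$ as in Step 3 above. Put $Z_\e=1-\sum_ip_i(1-\chi(p_i/\e))$ and $F_\e=\arctan(Z_\e/\e)$, and let $Y_\e=\sum_ip_i\one\{p_i\leq2\e\}$. Almost surely $0\leq Z_\e\leq Y_\e$ and $\partial Z_\e\cdot\partial\varphi_2=-2+O(Y_\e)$. By \eqref{eq:mecke1} the variables $U_\e=\e^{-1}\int_0^1Y_\e(X_t)dt$ have bounded means. Jensen's inequality gives
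\[
J(F_\e)\leq-\frac4{\e(1+U_\e)^2}+CU_\e\,.
\]
This tends to $-\infty$ in probability as $\e\to0$, which is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We abbreviate $\pi=\pi_{L,N}$, $\pi'=\pi_{L,N-1}$, $\kappa=Z_{L,N-1}/Z_{L,N}$ and $\cL_L=N^2G_L\cL$. We write $\eta^L_t=\eta(tN^2G_L)$, and $\E_\pi$ for expectation under the stationary process. The map $T$ always divides by $N$, and functions on $\King$ are regarded as functions of configurations through $T$.

\subsection{The microscopic form and its resolvent}

For $h:\Lambda\to\R$ let $\bar h$ be its average and $D(h)=\langle h,-Qh\rangle$, where the inner product refers to counting measure. The Cauchy-Schwarz inequality for $D$ gives, for every $a:\Lambda\to\R$,
\begin{equation}\label{eq:CS}
\langle a,h-\bar h\rangle^2\leq\langle a,G^sa\rangle\,D(h)\,,\qquad\text{and so}\qquad\max|h-\bar h|^2\leq G_L^sD(h)\,.
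\end{equation}
The choice $h=e_x$ shows $G^s_L\geq1/4$, so $G_L\geq c$ by \ref{A3}. The function $\Gamma_x=G(\cdot,x)/G_L$ has average zero and satisfies
\begin{equation}\label{eq:green}
\Gamma_x(x)=1\,,\qquad-G_LQ\Gamma_x=e_x-\frac1L\,,\qquad D(\Gamma_x)=\frac1{G_L}\,,\qquad|\Gamma_x|\leq C\,,
\end{equation}
where the last bound comes from \eqref{eq:CS}.

For $v:\Omega_{L,N}\to\R$ and $\xi\in\Omega_{L,N-1}$ put $v_\xi(x)=v(\xi+e_x)$. Since $\pi[\xi+e_x]\,u_L(\xi_x+1)=\kappa\,\pi'[\xi]$, we have
\begin{equation}\label{eq:microform}
\cE_L(f,v):=-\pi(v\,\cL_Lf)=\kappa N^2G_L\,\pi'\big(\langle v_\xi,-Qf_\xi\rangle\big)\,.
\end{equation}
This form need not be symmetric. We set
\[
\|v\|_L^2=\pi(v^2)+\cE_L(v,v)\,,\qquad\|f\|_*=\sup_{\|v\|_L\leq1}|\cE_L(f,v)|\,,
\]
and note that $\|f\|_L\leq\pi(f^2)^{1/2}+\|f\|_*$. The role of the gradient of $v$ is played by
\[
\gamma^v_x(\xi)=N\big(v_\xi(x)-\bar v_\xi\big)\,.
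\]

We will use the maximal inequality
\begin{equation}\label{eq:max}
\E_\pi\sup_{t\leq t_0}f(\eta^L_t)^2\leq C(t_0)\big(\pi(f^2)+\|f\|_*^2\big)\,.
\end{equation}
To prove it, apply Dynkin's formula. The martingale has second moment $2t_0\cE_L(f,f)$ at time $t_0$. For the drift write $\cL_Lf=b-\mathcal Sb$, where $\mathcal S$ is the symmetric part of $\cL_L$ in $L^2(\pi)$, so that $\|b\|_L=\|f\|_*$. Then use the bound $\E_\pi\sup_{t\leq t_0}(\int_0^t\mathcal Sb(\eta^L_s)ds)^2\leq24t_0\cE_L(b,b)$ of \cite[Lemma 2.4]{KLO12}.

Let $R^L_\lambda=(\lambda-\cL_L)^{-1}$ and $R_\lambda=(\lambda-\cG)^{-1}$. Theorem \ref{thm:main} will be deduced from the following estimate.

\begin{proposition}\label{prop:resolvent}
Assume \ref{A1}--\ref{A3}. For $\lambda,t_0>0$, $f\in C(\King)$ and $F\in\cC_0$,
\[
\limsup_L\ \E_\pi\sup_{t\leq t_0}\big|R^L_\lambda f(\eta^L_t)-F(X^L_t)\big|^2\leq C(\lambda,t_0)\,\|R_\lambda f-F\|_W^2\,.
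\]
\end{proposition}

It relies on two lemmas, which are proved in Section \ref{sec:lemmas}. For $F\in\cC_0$ we write $\partial_xF(\xi)$ for the derivative of $F$ at $T\xi$ in the part $\xi_x/N$.

\begin{lemma}\label{lem:compact}
We have $\kappa\to1$. If $\|v_L\|_L\leq1$, then every subsequence has a further subsequence along which, for some $v\in W$ with $\|v\|_W\leq C$,
\[
\pi(v_Lf)\to\mu(vf)\qquad\text{and}\qquad\pi'\Big(\sum_x\gamma_x^{v_L}\partial_xF\Big)\to\cE(F,v)
\]
for all $f\in C(\King)$ and $F\in\cC_0$. The constant $C$ depends only on \ref{A3}.
\end{lemma}

\begin{lemma}\label{lem:corrector}
For every $F\in\cC_0$ there are uniformly bounded $F_L:\Omega_{L,N}\to\R$ such that
\begin{enumerate}[label=(\alph*)]
\item $\sup_{\|v\|_L\leq1}\big|\cE_L(F_L,v)-\pi'\big(\sum_x\gamma^v_x\partial_xF\big)\big|\to0$,
\item $\E_\pi\sup_{t\leq t_0}|F_L(\eta^L_t)-F(X_t^L)|^2\to0$ for every $t_0$.
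\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:resolvent}]
The function $d_L=R_\lambda^Lf-F_L$ satisfies, for all $v$,
\[
\lambda\pi(d_Lv)+\cE_L(d_L,v)=\ell_L(v):=\pi\big((f-\lambda F_L)v\big)-\cE_L(F_L,v)\,.
\]
Taking first $v=d_L$ and then a general $v$ shows that $\|d_L\|_L+\|d_L\|_*\leq C(\lambda)\,\ell_L(v_L)$, where $v_L$ maximises $\ell_L$ over $\|v\|_L\leq1$. By the two lemmas, every limit point of $\ell_L(v_L)$ has the form
\[
\mu\big((f-\lambda F)v\big)-\cE(F,v)\qquad\text{with }v\in W,\ \|v\|_W\leq C\,.
\]
By Theorem \ref{thm:diffusion}(a), $v$ belongs to the domain of the Dirichlet form of $X$. So $\mu(fv)=\lambda\mu(vR_\lambda f)+\cE(R_\lambda f,v)$, and the limit point is at most $C(\lambda)\|R_\lambda f-F\|_W$. Now apply \eqref{eq:max} to $d_L$ and use Lemma \ref{lem:corrector}(b).
\end{proof}

\subsection{Compactness and correctors}\label{sec:lemmas}

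\begin{proof}[Proof of Lemma \ref{lem:compact}]
Put $\omega(n)=\theta/(NLw_L(n))$. By \ref{A1}, $\omega(n)=n/N+o(1)$ uniformly in $\e N\leq n\leq N$. We have the exact identity
\begin{equation}\label{eq:omega}
\kappa\,\pi'[\xi]\,\omega(\xi_x)=\pi[\xi+e_x]\,\omega(\xi_x+1)\,.
\end{equation}
Multiply it by $a(\xi_x/N)$, where $a(s)=(s-\alpha/2)_+$, and sum over $\xi$ and $x$. By \ref{A2}, the expectations on both sides converge to $\mu(\sum_ip_ia(p_i))>0$. Hence $\kappa\to1$.

Call a continuous function $\Psi$ on $[0,1]\times\King$ a \emph{field} if it vanishes whenever its first argument is below some $\e>0$. Put $\Psi_i(p)=\Psi(p_i,p^i)$, and let $\Psi_x(\xi)$ be the corresponding value for the part $\xi_x/N$ of $T\xi$. At most $1/\e$ of these numbers are non-zero, and $\sum_i\Psi_i^2$ is continuous on $\King$. The measure $\pi'$ is exchangeable and the rows of $G^s$ sum to zero, so
\[
\pi'\big(\langle\Psi,G^s\Psi\rangle\big)=G^s_L\,\pi'\Big(\sum_x\Psi_x^2-\frac1{L-1}\sum_{x\neq y}\Psi_x\Psi_y\Big)\,.
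\]
By \eqref{eq:CS}, \eqref{eq:microform}, \ref{A2} and \ref{A3} we conclude that
\[
\limsup_L\ \pi'\Big(\sum_x\gamma^{v_L}_x\Psi_x\Big)^2\leq C\,\mu\Big(\sum_i\Psi_i^2\Big)\,.
\]
Likewise $\limsup_L\pi(v_Lf)^2\leq\mu(f^2)$. A diagonal argument and the Riesz representation theorem give a subsequence, and $v$ and $g$ with $\mu(v^2)+\mu(|g|^2)\leq C$, such that
\[
\pi(v_Lf)\to\mu(vf)\qquad\text{and}\qquad\pi'\Big(\sum_x\gamma_x^{v_L}\Psi_x\Big)\to\mu\Big(\sum_ig_i\Psi_i\Big)
\]
for all $f\in C(\King)$ and all fields. The gradient of $F\in\cC_0$ is a field, so it only remains to verify \eqref{eq:ibp}.

Fix $\psi$ and $f$. Let $f_{xy}$ be the value of $f$ after emptying the sites $x$ and $y$, and consider
\[
J_L=\kappa\,\pi'\Big(\sum_{x\neq y}\big(\gamma^{v_L}_x-\gamma^{v_L}_y\big)\,\omega(\xi_x)\omega(\xi_y)\,\psi\big(\tfrac{\xi_x}N,\tfrac{\xi_y}N\big)f_{xy}\Big)\,.
\]
By \eqref{eq:CS}, $\max_x|\gamma_x^{v_L}|$ is bounded in $L^2(\pi')$, so we may replace $\omega(n)$ by $n/N$. Using the field $\Psi(s,q)=\sum_jsq_j[\psi(s,q_j)-\psi(q_j,s)]f(q^j)$, we find
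\[
J_L\to\mu\Big(\sum_{i\neq j}p_ip_j(g_i-g_j)\psi(p_i,p_j)f(p^{ij})\Big)\,.
\]
On the other hand $\gamma_x^{v_L}-\gamma_y^{v_L}=N[v_L(\xi+e_x)-v_L(\xi+e_y)]$, and \eqref{eq:omega} gives
\[
J_L=\pi\Big(v_L\sum_{x\neq y}\omega(\eta_x)\omega(\eta_y)\,N\Big[\psi\big(\tfrac{\eta_x-1}N,\tfrac{\eta_y}N\big)-\psi\big(\tfrac{\eta_x}N,\tfrac{\eta_y-1}N\big)\Big]f_{xy}\Big)\,.
\]
This converges to $-\mu(v\sum_{i\neq j}p_ip_j(\partial_1\psi-\partial_2\psi)(p_i,p_j)f(p^{ij}))$, which proves \eqref{eq:ibp}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:corrector}]
Let $F$ be as in \eqref{eq:cyl}, with all $\phi_k$ vanishing on $(-\infty,\e]$. Constants may depend on $F$. Choose a smooth $\chi$ equal to $0$ on $[0,\e/4]$ and to $1$ on $[\e/2,\infty)$, and define
\[
m_x(\eta)=\frac1N\sum_y\Gamma_x(y)\eta_y\,,\qquad F_L(\eta)=\Phi\Big(\Big(\sum_x\chi\big(\tfrac{\eta_x}N\big)\,\phi_k(m_x(\eta))\Big)_{k\leq m}\Big)\,.
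\]

\emph{Step 1: good configurations.} Fix $\delta<\e/4$ and let $S(\xi)=\{x:\xi_x\geq\e N/8\}$. Call $\xi$ \emph{good} if $|m_x(\xi)-\xi_x/N|\leq\delta$ for all $x\in S(\xi)$, and \emph{bad} otherwise. As $\Gamma_x$ is bounded, a bad $\xi$ satisfies
\[
\frac1{N^2}\sum_{x\neq y}\xi_x\xi_y\one\{|\Gamma_x(y)|>\delta/2\}\geq c\,\delta\,.
\]
By exchangeability, Markov's inequality and \ref{A3},
\begin{equation}\label{eq:bad}
\pi'[\xi\text{ is bad}]\leq\frac{C}{\delta^4L}\sum_y|\Gamma_x(y)|^3=o(G_L^{-2})\,.
\end{equation}

\emph{Step 2: Taylor expansion.} Fix $\xi$ and put $h(z)=F_L(\xi+e_z)$. For large $N$ only the at most $8/\e$ sites of $S(\xi)$ contribute to $h$. Thus $h(z)=\Theta((b_k(z))_k)$, where the $b_k$ run through the functions $\Gamma_x/N$ and $e_x/N$ with $x\in S(\xi)$. The first and second derivatives of $\Theta$ are bounded near $0$, uniformly in $\xi$ and $L$. Since $|b_k|\leq C/N$, Taylor's formula gives, in the norm of $\ell^1(\Lambda)$,
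\begin{equation}\label{eq:taylor}
\Big\|Qh-\sum_k\partial_k\Theta(0)\,Qb_k\Big\|_1\leq C\sum_k\Big(\frac{\|Qb_k\|_1}N+D(b_k)\Big)\,.
\end{equation}
With \eqref{eq:green}, $\|Qe_x\|_1\leq2$ and $D(e_x)\leq1$, this shows for every $\xi$ that
\begin{equation}\label{eq:crude}
\|NG_LQh\|_1\leq CG_L\,.
\end{equation}
Now let $\xi$ be good and $N$ large. For $x\in S(\xi)$, either $\xi_x\geq\e N/2$ and the cutoff equals $1$, or $m_x(\xi+e_z)<\e$ for all $z$ and the $\phi_k$ vanish. So the functions $e_x/N$ can be left out of \eqref{eq:taylor}. The derivative of $\Theta$ at $0$ in the variable $\Gamma_x/N$ is $\partial_xF+O(\delta)$. By \eqref{eq:green},
\begin{equation}\label{eq:fine}
\Big\|NG_LQh+\sum_x\partial_xF\,\Big(e_x-\frac1L\Big)\Big\|_1\leq C\Big(\delta+\frac1N\Big)\,.
\end{equation}

\emph{Step 3: proof of (a).} Both $Qh$ and $\gamma^v$ sum to zero over $\Lambda$. Hence $\cE_L(F_L,v)=\kappa\pi'(\langle\gamma^v,-NG_LQh\rangle)$ and $\langle\gamma^v,e_x-1/L\rangle=\gamma^v_x$. By \eqref{eq:CS}, $\pi'(\max|\gamma^v|^2)\leq C\|v\|_L^2$. In view of \eqref{eq:crude} and \eqref{eq:fine}, the supremum in (a) is at most
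\[
C\Big(\delta+\frac1N+|\kappa-1|+G_L\,\pi'[\xi\text{ is bad}]^{1/2}\Big)\,.
\]
Use \eqref{eq:bad}, and then let $\delta\to0$.

\emph{Step 4: proof of (b).} Fix $a>0$. Let $\zeta$ be smooth, equal to $0$ on $[-a,a]$ and to $1$ outside $[-2a,2a]$, and put $d=\zeta(F_L-F)$. Each $d_\xi$ has the form considered in Step 2, so it satisfies \eqref{eq:crude}. If $\delta$ is small and $N$ is large, then $d_\xi\equiv0$ for all good $\xi$. As in Step 3 we get $\|d\|_*\to0$. The bound \eqref{eq:bad} also holds under $\pi$, so $\pi(d^2)\to0$. By \eqref{eq:max}, the probability that $|F_L-F|$ exceeds $2a$ before time $t_0$ tends to zero. This suffices because $F_L-F$ is bounded.
\end{proof}

\subsection{Convergence of the processes}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Tightness.} By uniform integrability it suffices to treat the stationary process. The set $R_1C(\King)$ is dense in $W$. By Proposition \ref{prop:resolvent}, for $F\in\cC_0$ the process $F(X^L_t)$ is therefore approximated arbitrarily well, uniformly on bounded time intervals, by processes $R^L_1f(\eta^L_t)$. Their drifts $\cL_LR_1^Lf$ are bounded by $2\|f\|_\infty$. Since $\King$ is compact and $\cC_0$ is a dense algebra, these are the hypotheses of the tightness criterion \cite[Theorems 3.9.1 and 3.9.4]{EK86}.

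\emph{Semigroups.} Say that $f_L\in L^2(\pi)$ converges \emph{strongly} to $f\in L^2(\mu)$ if
\[
\inf_{F\in C(\King)}\Big(\|f-F\|_{L^2(\mu)}+\limsup_L\|f_L-F\|_{L^2(\pi)}\Big)=0\,.
\]
By Proposition \ref{prop:dense} and Lemma \ref{lem:W}(c), $\cC_0$ is dense in $W$. So Proposition \ref{prop:resolvent} shows that $R_\lambda^Lf\to R_\lambda f$ strongly for continuous $f$. As $\lambda R^L_\lambda$ is a contraction, resolvents preserve strong convergence. The operator $(1-t\cL_L/n)^{-n}$ is the average of $e^{s\cL_L}$ over a gamma variable $s$ with mean $t$ and variance $t^2/n$. Therefore
\[
\big\|\big(e^{t\cL_L}-(1-t\cL_L/n)^{-n}\big)R_1^Lf\big\|_{L^2(\pi)}\leq\frac{2t\|f\|_\infty}{\sqrt n}\,,
\]
and the same holds for $\cG$. Hence $e^{t\cL_L}R_1^Lf\to e^{t\cG}R_1f$ strongly. By density and contractivity, the semigroups preserve strong convergence.

\emph{Finite-dimensional distributions.} Multiplication by a continuous function also preserves strong convergence. By the Markov property, for $f_1,\dots,f_k\in C(\King)$ the uniformly bounded functions $\eta\mapsto\E_\eta\prod_jf_j(X^L_{t_j})$ converge strongly to $p\mapsto\E_p\prod_jf_j(X_{t_j})$. Uniform integrability and \ref{A2} imply $\nu\ll\mu$. They also allow us to replace both functions by one bounded continuous function, with arbitrarily small error under the initial laws and under $\nu$. The claim follows from the convergence in law of $X_0^L$.
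\end{proof}

\section{Proof of Theorem \ref{thm:any}}\label{sec:any}

Throughout this section we assume \ref{B1} and \ref{B2}, take $r\equiv1/L$, and let $L$ be large. Then $G_L=1-1/L$, \ref{A3} holds, and $D(h)=\sum_x(h(x)-\bar h)^2$. Let $\nu=f\pi$ be an exchangeable probability measure. Put $\psi=\sqrt f$ and
\[
\cD=-\pi(\psi\cL\psi)=\kappa\,\pi'\big(D(\psi_\xi)\big)\,.
\]
By \ref{B1} and \ref{B2}, $\min_\eta\pi[\eta]\geq e^{-CL\log L}$, and so
\begin{equation}\label{eq:apriori}
\log f\leq CL\log L\,.
\end{equation}

\begin{proposition}\label{prop:lsi}
For all exchangeable $\nu$ and all $\e\in[L^{-1/4},1]$,
\[
H(\nu\,|\,\pi)\leq C\big(\e N^2\cD+\e^{-2}\big)\,.
\]
\end{proposition}

We prepare the proof by showing that configurations with an overfull bulk are unstable. Let $\sigma_x=(\eta_x-A)_+$ and $M=\sum_x\sigma_x$.

\begin{lemma}\label{lem:overfull}
For all small enough $\delta>0$ we have $\nu[M\leq\delta N]\leq C(\cD+L^{-3})$.
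\end{lemma}

\begin{proof}
The event is empty if $A=0$, so let $A\geq1$. Let $c_j$ be the number of sites with occupation $j$. If $M\leq\delta N$, then $\sum_{j\leq A}jc_j\geq(1-(A+1)\delta)N$, which exceeds $(\rho+\rho_c)L/2$ for small $\delta$. If $c_j/w(j)-j\delta'L$ is non-increasing in $j\leq A$, then Chebyshev's association inequality gives $\sum_{j\leq A}jc_j\leq(\rho_c+A^2\delta')L$. For small $\delta'>0$ the event is therefore covered by the sets
\[
E_j=\Big\{\frac{c_j}{w(j)}\geq\frac{c_{j-1}}{w(j-1)}+\delta'L\Big\}\,,\qquad1\leq j\leq A\,.
\]

Give $\eta^0$ the distribution $\one_{E_j}\pi$ and choose a site $y$ uniformly. Obtain $\eta^{k+1}$ from $\eta^k$ by moving one particle to $y$ from a uniformly chosen site $x\neq y$ with occupation $j$. We do this $K=O(\log L)$ times. Let $c_j$ and $c_{j-1}$ now refer to the sites other than $y$ in $\eta^0$. Summing over the possible pasts, the mass of a given value of $(\eta^k,y)$ is at most $\pi[\eta^k]$ times
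\[
\frac1L\,\frac{w_L(\eta^0_y)}{w_L(\eta_y^0+k)}\prod_{i=0}^{k-1}\frac{(c_{j-1}+i+1)\,w_L(j)}{(c_j-i)\,w_L(j-1)}\leq C(1+k)\beta^k\,,\qquad\text{for some }\beta<1\,.
\]
Here we used the definition of $E_j$ and the bound $w_L(n)\leq CL(1+k)w_L(n+k)$. At each step there are at least $cL$ choices for $x$, and $u_L(j)\geq c$. So the mean square of $\psi(\eta^{k+1})-\psi(\eta^k)$ is at most $C(1+k)\beta^k\cD$. Choose $K$ so that the distribution of $\eta^K$ is at most $L^{-3}\pi$. The triangle inequality in $L^2$ gives $\nu[E_j]^{1/2}\leq L^{-3/2}+C\cD^{1/2}$.
\end{proof}

Fix such a $\delta$ with $\delta<1-\rho_c/\rho$. We now make the site $L$ a reservoir. Put
\[
\tau(n)=\frac{\one\{n\geq A\}}{Lw_L(n)}\,,\qquad S=\sum_x\tau(\eta_x)\,,\qquad\hat\nu=\frac{\tau(\eta_L)}{\nu(\tau(\eta_L))}\,\nu\,.
\]
On $\{\eta_x\geq A\}$ the weight $\tau(\eta_x)$ is comparable to $\sigma_x+1/L$, so $cM\leq S\leq CN$. For symmetric functions $F$ we have $\hat\nu(F)=\nu(SF)/\nu(S)$.

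Let $P=w_L/z$ be the normalisation of $w_L$ on $\{0,\dots,N\}$. Then $z\to1$. Write $\mathbf P=P^{\otimes(L-1)}$, and identify a configuration in $\Omega_{L,N}$ with its first $L-1$ coordinates. Then
\begin{equation}\label{eq:hat}
\frac{d\hat\nu}{d\mathbf P}=\hat f:=\hat c\,f\,\one\{\eta_L\geq A\}\,,\qquad\hat c=\frac{z^{L-1}}{LZ_{L,N}\,\nu(\tau(\eta_L))}\,.
\end{equation}
In particular $\hat\pi$ is $\mathbf P$ conditioned on $\sum_{x<L}\eta_x\leq N-A$. This gives a short proof of the static statement, which for $\theta\leq1$ is essentially contained in \cite{CGG22}.

\begin{lemma}\label{lem:static}
If \ref{A1} holds as well, then \ref{A2} holds with $\alpha=1-\rho_c/\rho$.
\end{lemma}

\begin{proof}
Under $\mathbf P$ the points $\eta_x/N$ converge to a Poisson process on $(0,1]$ with intensity $\theta\,ds/s$. The sites with $A<\eta_x\leq\e N$ have expected total mass $O(\e N)$, and those with $\eta_x\leq A$ have total mass $(1-\alpha+o(1))N$ in probability. The sum $\Sigma$ of the Poisson points has density proportional to $s^{\theta-1}$ on $(0,1]$, and given $\Sigma=s\leq1$ the ranked points have law $\PD_{[0,s]}(\theta)$ \cite{ABT99}. Under $\hat\pi$ the limit is conditioned on $\Sigma\leq\alpha$, and the site $L$ adds the part $\alpha-\Sigma$. By \eqref{eq:mecke1} the resulting partition has law $\mu$. It also follows that $M/N\to\alpha$ and $S/N\to\alpha/\theta$ in $\hat\pi$-probability. For $F\in C(\King)$, bounded convergence gives
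\[
\pi\big(F\one\{M>\delta N\}\big)=\pi(S)\,\hat\pi\Big(\frac{F\one\{M>\delta N\}}S\Big)=\frac{\theta\,\pi(S)}{\alpha N}\big(\mu(F)+o(1)\big)\,.
\]
Lemma \ref{lem:overfull} with $f=1$ shows $\pi[M>\delta N]\to1$, and the choice $F=1$ identifies the prefactor. The same argument applies with $N-1$ particles.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lsi}]
\emph{Step 1: reduction to $\hat H=H(\hat\nu\,|\,\mathbf P)$.} By \eqref{eq:apriori} we may assume that $\cD$ is smaller than any fixed constant. Then $\nu[M>\delta N]\geq1/2$ by Lemma \ref{lem:overfull}, so that
\[
c\leq\nu(\tau(\eta_L))=\nu(S)/L\leq C\,.
\]
The same holds for $\pi$. For $\nu=\pi$ the constant $\hat c$ in \eqref{eq:hat} is at least $1$, so in general $\hat c\geq c$. Since $\hat\nu(\log_-f)\leq C\nu(\log_-f)\leq C$, we get
\[
\hat H=\hat\nu(\log f)+\log\hat c\geq c\,\nu\big(\one\{M>\delta N\}\log_+f\big)-C\,.
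\]
On $\{M\leq\delta N\}$ we use \eqref{eq:apriori} and Lemma \ref{lem:overfull}, and obtain
\begin{equation}\label{eq:reduce}
H(\nu\,|\,\pi)\leq C\big(\hat H+L\log L\cdot\cD+1\big)\,.
\end{equation}

For later use, let $\xi\in\Omega_{L,N-1}$ with $\xi_L\geq A$. Then
\[
\hat c\,\mathbf P[\xi_1,\dots,\xi_{L-1}]\leq C\,\mathfrak m[\xi]\,,\qquad\text{where }\mathfrak m[\xi]=\kappa\,\pi'[\xi]\,\tau(\xi_L)\,.
\]
By exchangeability we may average over the position of the reservoir. With $S\leq CN$ this gives
\begin{equation}\label{eq:m}
\mathfrak m\big(D(\psi_\xi)\big)\leq C\cD\,,\qquad L\,\mathfrak m\big((\psi_\xi(L)-\bar\psi_\xi)^2\big)\leq CN\cD\,.
\end{equation}

\emph{Step 2: two blocks.} Put $b_a(k)=a(a+1)\cdots(a+k-1)/k!$ and $d=1/L$. Then $b_d(0)=1$, and $b_d(k)$ is comparable to $1/(kL)$ for $1\leq k\leq N$. Given $\eta$, colour each site with $\eta_x\geq A$ \emph{red}, independently, with probability $c_0b_d(\sigma_x)/w_L(\eta_x)$. For a small constant $c_0$ these probabilities lie in $[c,1]$. Let $Y_x$ be the symbol ``red'' if $x$ is red, and $Y_x=\eta_x$ otherwise.

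Let $H_1$ and $H_2$ be the conditional relative entropies of $\hat\nu$ with respect to $\mathbf P$, given $(\sigma_x)_{x<L}$ and given $(Y_x)_{x<L}$ respectively. We claim that
\begin{equation}\label{eq:blocks}
\hat H\leq C(H_1+H_2)\,.
\end{equation}
Consider first a single site, with law $FP$. Let $P_1$ be the restriction of $P$ to $\{0,\dots,A\}$, and let $P_2$ be $P$ multiplied by the probability of being red. Let $a_i$ be the $P_i$-average of $F$, and $\phi(a|b)=a\log(a/b)-a+b$. Then $H_i=P_i(\phi(F|a_i))$. We have $P\leq C(P_1+P_2)$, and $\phi(a|b)\leq3(\sqrt b-\sqrt a)^2$ for $a\leq b$. With $b=\max(a_1,a_2)$,
\[
\Ent_P(F)\leq P\big(\phi(F|b)\big)\leq C\big(H_1+H_2+(\sqrt{a_1}-\sqrt{a_2})^2\big)\,.
\]
Both $P_1$ and $P_2$ give mass at least $c$ to the point $A$. Hence $(\sqrt{F(A)}-\sqrt{a_i})^2\leq\phi(F(A)|a_i)\leq CH_i$, which proves \eqref{eq:blocks} for one site.

Equivalently, the relative entropies of $\sigma_x$ and of $Y_x$ add up to at most $2-c$ times that of $\eta_x$. In this form the inequality tensorises in the usual way. Indeed, expand all three entropies by the chain rule. By convexity, the conditional relative entropies of $\sigma_x$ and $Y_x$ can only increase if we condition on $\eta_1,\dots,\eta_{x-1}$ in place of their own pasts, and then the one-site bound applies.

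\emph{Step 3: the bulk.} Given $(\sigma_x)_{x<L}$, the occupations of the sites with $\sigma_x=0$ are independent under $\mathbf P$, with weights on $\{0,\dots,A\}$ that are bounded below. The logarithmic Sobolev inequality for this product measure gives
\[
H_1\leq C\sum_{x<L}\mathbf P\Big(\one\{\eta_x<A\}\Big(\sqrt{\hat f(\eta+e_x)}-\sqrt{\hat f(\eta)}\Big)^2\Big)\,,
\]
where the added particle is taken from the site $L$. The terms with $\eta_L<A$ vanish. Those with $\eta_L=A$ contribute at most $CL\,\hat\nu[\eta_L=A]\leq CL\tau(A)\leq C$. Those with $\eta_L>A$ contribute at most $C\,\mathfrak m(\sum_x(\psi_\xi(x)-\psi_\xi(L))^2)$. By \eqref{eq:m},
\begin{equation}\label{eq:H1}
H_1\leq C(N\cD+1)\,.
\end{equation}

\emph{Step 4: the red sites.} Condition on $Y=(Y_x)_{x<L}$. Let $R$ be the set of red sites $x<L$, and put $n=|R|$ and $m=\sigma_L+\sum_{x\in R}\sigma_x$. Under $\hat\nu$ all of these are functions of $Y$. Under $\mathbf P$ the $\sigma_x$, $x\in R$, are independent with law proportional to $b_d$ on $\{0,\dots,N-A\}$. Conditioned further on $\sum_R\sigma_x\leq m$, they follow the Dirichlet-multinomial law $\DM_m$ of Appendix \ref{app:moran}, with the site $L$ as the distinguished site. Therefore
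\begin{equation}\label{eq:H2split}
H_2=\hat\nu\Big(\frac{\Ent_{\DM_m}(\psi^2)}{\DM_m(\psi^2)}\Big)+\hat\nu\Big(-\log\mathbf P\Big[\sum_{x\in R}\sigma_x\leq m\,\Big|\,Y\Big]\Big)\,.
\end{equation}

The probability in the second term equals $b_{1+nd}(m)/b_{1+d}(N-A)^n$. Since $b_{1+a}(k)=\prod_{i\leq k}(1+a/i)$ and $nd\leq1$, its negative logarithm is at most $C+\log\frac{N+1}{m+1}$. Let $m^*$ be the sum of $\sigma_x$ over all red sites of $\Lambda$. If $\eta_L\geq A$, then the site $L$ is red with probability at least $c$, independently of $m$, and in that case $m=m^*$. By exchangeability,
\begin{align*}
\hat\nu\Big(\log\frac{N+1}{m+1}\Big)&\leq\frac CL\,\nu\Big(\sum_{x\text{ red}}\tau(\eta_x)\log\frac{N+1}{m^*+1}\Big)\\
&\leq\frac CL\,\nu\Big((m^*+1)\log\frac{N+1}{m^*+1}\Big)\leq C\,.
\end{align*}

To the first term of \eqref{eq:H2split} we apply Lemma \ref{lem:moran}. The inner sum in \eqref{eq:moranform} is at most $CN^2D(\psi_\xi)$. After averaging over $Y$, the configuration $\xi$ carries the total weight $\hat c\,\mathbf P[\xi_1,\dots,\xi_{L-1}]$. By \eqref{eq:m} the first term is thus at most
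\[
C\e N^2\cD+C\e^{-2}\,\hat\nu\Big(1+\log^2\frac L{\max(n,1)}\Big)\,.
\]
Under $\mathbf P$ the number $n$ is binomial, and $\mathbf P[n<cL]\leq e^{-cL}$. The entropy inequality gives $\hat\nu[n<cL]\leq C(\hat H+1)/L$. Altogether
\begin{equation}\label{eq:H2}
H_2\leq C\e N^2\cD+C\e^{-2}\Big(1+\frac{\log^2L}L\,\hat H\Big)\,.
\end{equation}
Insert \eqref{eq:H1} and \eqref{eq:H2} into \eqref{eq:blocks}. As $\e\geq L^{-1/4}$, the term containing $\hat H$ can be absorbed on the left. The proposition follows from \eqref{eq:reduce}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:any}]
The first statement is Lemma \ref{lem:static}. On the complete graph, a random permutation of the initial sites does not change the law of $X^L$. So we may assume that the law of $\eta^L_t$ is exchangeable. Its relative entropy $H(t)$ with respect to $\pi$ satisfies $H'\leq-4N^2G_L\cD$.

By Proposition \ref{prop:lsi}, $H'\leq-H/(C\e)$ as long as $H\geq2C\e^{-2}$. Put $\e_k=2^kL^{-1/4}$. By \eqref{eq:apriori} the entropy falls below $2C\e_0^{-2}$ within time $O(L^{-1/4}\log L)$. As long as $\e_k\leq1$, it then takes time $O(\e_k)$ to pass from $2C\e_{k-1}^{-2}$ to $2C\e_k^{-2}$. Hence $\limsup_LH(t)\leq C(1+t^{-2})$ for every $t>0$.

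In particular the densities at time $t$ are uniformly integrable. Choose a subsequence along which $X^L_{1/k}$ converges in law for every $k$, and apply Theorem \ref{thm:main} from each time $1/k$. This gives the convergence. The bound on $H(\nu_t|\mu)$ follows by lower semicontinuity.

The set on which $d\nu_1/d\mu$ exceeds $K>1$ has $\nu_1$-mass at most $C/\log K$. By the spectral gap, $\|\nu_{1+t}-\mu\|_{TV}\leq C/\log K+\sqrt Ke^{-ct}$, and we take $K=e^{ct}$.

Finally, $\varphi_2^2\leq\alpha\varphi_3$ on $\King_\alpha$, so $\varphi_3/4\leq V\leq\varphi_3$. By Theorem \ref{thm:diffusion}(b), the function $y(t)=\nu_t(V)\geq0$ satisfies $y'\geq3\alpha-C\sqrt y$. Wherever $y(t)<3\alpha t$ this gives $y'(t)\geq3\alpha-C\sqrt t$, and hence $y(t)\geq3\alpha t-Ct^{3/2}$ for all $t>0$.
\end{proof}

\section{Applications and conclusion}\label{sec:app}

We first verify \ref{A3}. If $r$ is symmetric with spectral gap bounded below, then $G_L$ and $\sum_yG(y,x)^2$ are of order one, which is enough. This covers transitive expanders.

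Now let $\Lambda=(\Z/\ell\Z)^d$ with $d\geq2$. Let $r$ be induced by a fixed step distribution whose finite support generates $\Z^d$, and which is centred if $d=2$. The eigenvalues $\lambda(k)=\sum_zr(z)(1-e^{ik\cdot z})$ of $-Q$, indexed by $k\in\frac{2\pi}\ell\Z^d\cap(-\pi,\pi]^d$, satisfy $\operatorname{Re}\lambda(k)\geq c|k|^2$ and $|\lambda(k)|\leq2$. Moreover
\[
G_L=\frac1L\sum_{k\neq0}\operatorname{Re}\frac1{\lambda(k)}\,,\qquad G^s_L=\frac1L\sum_{k\neq0}\frac1{\operatorname{Re}\lambda(k)}\,.
\]
For $d\geq3$ both are of order one, and $G_L$ converges to the Green function of the walk on $\Z^d$ at the origin. For $d=2$ we have $|\lambda(k)|\leq C|k|^2$, so both are of order $\log L$. By the Hausdorff-Young inequality,
\[
\frac1L\sum_y|G(y,x)|^3\leq C\Big(L^{-3/2}\sum_{k\neq0}|k|^{-3}\Big)^2\,.
\]
The right-hand side is bounded for $d=2$ and tends to zero for $d\geq3$. Hence \ref{A3} holds. By Lemma \ref{lem:static}, Theorem \ref{thm:main} applies to the process \eqref{eq:example} on all these graphs, for every $\theta>0$ and every $\rho>A/2$.

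Our second example is the zero-range process with $u_L(n)=n/(n-1+\theta/L)$, considered in \cite{JCG20}. Its weights $w_L=b_{\theta/L}$ satisfy \ref{A1}, \ref{B1} and \ref{B2} with $A=0$, so $\alpha=1$. For this model the formula for $\cG V$ has a microscopic counterpart. It yields the coarsening exponent $1/2$, which is the one predicted for mean-field zero-range processes in \cite{Go03}.

\begin{proposition}\label{prop:coarse}
Let $u_L(n)=n/(n-1+\theta/L)$ and $r\equiv1/L$, and suppose that $\max_x\eta_x(0)=o(N)$. Then, for all $t>0$,
\[
3t-Ct^{3/2}\leq\liminf_L\E\varphi_3(X^L_t)\leq\limsup_L\E\varphi_3(X^L_t)\leq12t\,.
\]
In particular, every limit point in Theorem \ref{thm:any} satisfies $\nu_t\to\delta_{(0,0,\dots)}$ as $t\to0$.
\end{proposition}

\begin{proof}
The lower bound is part of Theorem \ref{thm:any}. Put
\[
S_k(\eta)=\sum_x\binom{\eta_x+\theta/L}k\,,\qquad U=S_3-\frac{S_2(S_2-1)}{2(N+\theta)}\,,
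\]
so that $6U/N^3=V+O(1/N)$. For $\xi\in\Omega_{L,N-1}$ and $a_y=\xi_y+\theta/L$,
\[
U(\xi+e_y)-U(\xi)=\frac{a_y}2\Big(a_y-1-\frac{2S_2(\xi)+a_y-1}{N+\theta}\Big)\,.
\]
These increments sum to zero over $y$, because $\sum_ya_y=N-1+\theta$ and $\sum_ya_y(a_y-1)=2S_2(\xi)$. So $\cL U(\eta)=\sum_xu_L(\eta_x)[U(\eta-e_x)-U(\eta)]$. Using $u_L(\xi_x+1)a_x=\xi_x+1$, we find
\[
\cL U=\frac N2-\frac{1+\theta}{2(N+\theta)}\sum_x\eta_x\Big(\eta_x-1+\frac\theta L\Big)+O(1)\,.
\]
In other words, $\cL_L(6U/N^3)=3-3(1+\theta)\varphi_2+O(1/N)$. Hence $\E V(X^L_t)\leq3t+o(1)$, and $\varphi_3\leq4V$ completes the proof.
\end{proof}

Zero-range and inclusion dynamics with the same stationary weights thus have different scaling limits, while within the zero-range class the limit depends only on $\theta$ and $\alpha$. Two questions are left open. The first is whether $X$ is a Feller process with a unique entrance law from each point, cf.\ Remark \ref{rem:open}. The second concerns the one-dimensional ring, where \ref{A3} fails and the positions of the clusters should remain part of the limiting state.

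\appendix
\section{A logarithmic Sobolev inequality for the Moran model}\label{app:moran}

Consider $n$ ordinary sites with parameter $a_x=d$, where $0<nd\leq1$, and one distinguished site with parameter $a_x=1$. Put $\vartheta=1+nd$ and $B(\sigma)=\prod_xb_{a_x}(\sigma_x)$, with $b_a$ as in Section \ref{sec:any}. Let $\DM_m=B/b_\vartheta(m)$ be the Dirichlet-multinomial law on configurations with $m$ particles. In the Moran model a particle moves from $x$ to $y\neq x$ at rate $\sigma_x(\sigma_y+a_y)$. This chain is reversible for $\DM_m$, with Dirichlet form
\begin{equation}\label{eq:moranform}
\mathcal Q(\psi)=\frac12\sum_{\xi}\frac{B(\xi)}{b_\vartheta(m)}\sum_{x,y}(\xi_x+a_x)(\xi_y+a_y)\big(\psi(\xi+e_x)-\psi(\xi+e_y)\big)^2\,,
\end{equation}
where $\xi$ has $m-1$ particles. The next lemma is a finite version of an inequality for the Ethier-Kurtz diffusion \cite{FSWX11}, and its proof uses the classical expansion in lines of descent \cite{Ta84}. For $n=0$ there is only one state and nothing to prove.

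\begin{lemma}\label{lem:moran}
Let $\ell=1+|\log(nd)|$. There is a universal constant $C$ such that, for all $m\geq0$, all $\e\in(0,1]$ and all $\psi$ that are symmetric in the ordinary sites,
\[
\Ent_{\DM_m}(\psi^2)\leq\e\,\mathcal Q(\psi)+C\ell^2\e^{-2}\,\DM_m(\psi^2)\,.
\]
\end{lemma}

\begin{proof}
Let $\mathsf D_k$ be the kernel that deletes one of $k$ particles uniformly. Let $\mathsf U_k$ be the P\'olya kernel that adds to $k$ particles a new one, at $y$ with probability $(\sigma_y+a_y)/(k+\vartheta)$. The generator for $k$ particles is $\cM_k=\lambda_k(\mathsf D_k\mathsf U_{k-1}-\mathrm{Id})$, where $\lambda_k=k(k-1+\vartheta)\geq k^2$. It satisfies the consistency relation $\cM_k\mathsf D_k=\mathsf D_k\cM_{k-1}$ \cite{CGR21}. The kernels $\mathsf K_k=\mathsf D_m\cdots\mathsf D_{k+1}\mathsf U_k\cdots\mathsf U_{m-1}$ therefore satisfy $\cM_m\mathsf K_k=\lambda_k(\mathsf K_{k-1}-\mathsf K_k)$. Hence
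\[
e^{t\cM_m}=\sum_{k=0}^m\PP[J_t=k]\,\mathsf K_k\,,
\]
where $J$ is the pure death process with rates $\lambda_k$, started from $m$. The exponential Markov inequality with parameter $k^2/2$, applied to the sum of the holding times, gives $\PP[J_t\geq k]\leq\exp(-tk^2/2+2k)$.

Pass to orbits under permutations of the ordinary sites. Consider an orbit with $k$ particles and $j$ occupied ordinary sites. Generating it by the P\'olya urn in one fixed order shows that its $\DM_k$-probability is at least
\[
\frac{n(n-1)\cdots(n-j+1)\,d^j}{(k+1)!}\geq\frac{e^{-k\ell}}{(k+1)!}\,.
\]
Since $\DM_k\mathsf U_k\cdots\mathsf U_{m-1}=\DM_m$, the density of $\mathsf K_k$ on orbits with respect to $\DM_m$ is at most $(k+1)!\,e^{k\ell}$. Using $\log(k+1)!\leq Ck^{4/3}$ and Young's inequality, the heat kernel on orbits is bounded for $t\leq1$ by
\[
\sum_{k\geq0}\exp\big(-tk^2/2+Ck^{4/3}+k\ell\big)\leq\exp(C\ell^2t^{-2})\,.
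\]
For a reversible Markov semigroup $P_t$ with Dirichlet form $\mathcal Q$, a bound $\|P_t\|_{2\to\infty}\leq e^{\beta}$ implies $\Ent(\psi^2)\leq2t\mathcal Q(\psi)+2\beta\|\psi\|_2^2$ \cite[Theorem 2.2.3]{Da89}. The choice $t=\e/2$ proves the lemma.
\end{proof}

\end{document}
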